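\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}_2}
\newcommand{\sprod}[2]{\langle #1, #2 \rangle}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Det}{\mathsf{Det}}
\newcommand{\Rand}{\mathsf{Rand}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\sfat}{\operatorname{sfat}}

\begin{document}

\title{The Power of Randomization for Convex Optimization in the Oracle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The Power of Randomization for Convex Optimization}
\institute{}
\maketitle

\begin{abstract}
We show that randomization can polynomially reduce the first-order oracle complexity of Lipschitz convex minimization, and we determine the largest possible gain. We construct a norm on $\R^n$ for which minimizing a $1$-Lipschitz convex function over the unit ball to constant accuracy takes $\Omega(n^{1/2}/\log^2 n)$ queries deterministically, but only $O(n^{3/8})$ queries with randomization. If the domain need not be the unit ball, the gap can be cubic.

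We also prove that the gap is never more than cubic, for any norm and any convex domain, up to a constant-factor change in the accuracy $\eps$ and a factor polynomial in $1/\eps$. The proof includes a deterministic method that works in every geometry and needs only a separation oracle. Under a growth condition on the geometry, this method is optimal up to a constant factor among all separation oracle methods, randomized or not.
\end{abstract}

\section{Introduction}

Let $\|\cdot\|$ be a norm on $\R^n$ with unit ball $B$ and dual norm $\|\cdot\|_*$, and let $K \subseteq B$ be a known nonempty compact convex set. We want to minimize over $K$ a convex function $f\colon \R^n \to \R$ that is $1$-Lipschitz with respect to $\|\cdot\|$. A query at any $x \in \R^n$ returns $f(x)$ and a subgradient $\nabla f(x)$. For $\eps \in (0,1]$, the task is to output $x \in K$ with $f(x) \le \min_K f + \eps$. We write $\Det(K,\eps)$ for the worst-case number of queries made by the best deterministic algorithm. We write $\Rand(K,\eps)$ for the same quantity for randomized algorithms that succeed with probability at least $2/3$. The norm will be clear from the context, and only queries are counted.

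This model goes back to Nemirovski and Yudin~\cite{NY83}. In low dimension the best algorithms are cutting plane methods (see~\cite{JLSW20} for their history), and in high dimension they are variants of mirror descent. Dadush, Hojny, Huiberts and Weltge~\cite{DHHW} gave a Frank--Wolfe method on the cone of valid inequalities, whose rate is dimension-free in any norm that admits a suitable smooth potential. None of these approaches needs randomness to attain its query bound. They also use a subgradient only as an inequality that is valid for the minimizer, so they work equally well with a separation oracle (SO).

In the classical geometries, such methods cannot be improved. Nemirovski and Yudin proved nearly matching lower bounds for randomized algorithms. Braun, Guzm\'an and Pokutta~\cite{BGP17} showed that deterministic and randomized complexity have the same order for the box and for $\ell_p$-balls. These results support the common view that randomization has little to offer in this model, see for instance~\cite{WS19}. We ask whether this is a feature of convex optimization or only of the geometries examined so far.

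In this paper, we show that it depends on the geometry. Our main result (Theorem~\ref{thm:ball}) gives, for every large $n$, a norm on $\R^n$ whose unit ball satisfies
\[
 \Det(B,1/4) = \Omega(n^{1/2}/\log^2 n)
 \qquad\text{and}\qquad
 \Rand(B,\eps) = O(n^{3/8}/\eps^4)
\]
for all $\eps \ge 1/\ln n$. To our knowledge, this is the first polynomial separation between deterministic and randomized query complexity in this model. The lower bound also holds, at a smaller constant accuracy, for randomized algorithms in the SO model. Thus neither cutting plane methods, nor mirror descent with any regularizer, nor the method of~\cite{DHHW} with any potential is optimal for this norm.

For general domains we find the exact exponent of the largest gap. For every $h$ there is a polytope $K$ such that, in the $\ell_\infty$-norm, $\Det(K,1/4) \ge h$ and $\Rand(K,\eps) = O(h^{1/3}/\eps^4)$ for all $\eps$ (Theorem~\ref{thm:cubic}). Conversely, every norm and every domain satisfy
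\[
 \Det(K,\eps) = O\Big(\frac{\log(2/\eps)}{\eps^3}\,\big(\Rand(K,\eps/64)+1\big)^3\Big)
\]
(Theorem~\ref{thm:limit}). On the way, we bound the complexity of the SO model in every geometry in terms of its sequential fat-shattering dimension (Theorem~\ref{thm:so}). The upper and lower bounds agree up to a constant factor whenever this dimension grows like $\eps^{-p}$ with $p>1$.

Our examples are built for the purpose, and two questions remain open. We do not know whether there is a domain on which randomization helps for functions that are Lipschitz in the Euclidean norm. For $K=B$, we only locate the exponent of the largest gap between $4/3$ and $3$.

Randomization is known to help in related models, such as finite sums with access to single summands~\cite{WS16} and nonsmooth nonconvex optimization~\cite{JKLSZ23}. Deterministic and randomized algorithms are also studied separately under memory constraints~\cite{Blanchard24,MNS26}. We have a single convex function and no such constraint.

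A second line of related work is online learning. There, mirror descent is nearly optimal in essentially every geometry~\cite{SST11}, and the optimal rate is governed by sequential complexity measures~\cite{RST15}. Sridharan~\cite{Sridharan12} deduces that mirror descent is also nearly optimal for oracle-based minimization when these measures agree with their classical counterparts for independent samples. Theorem~\ref{thm:ball} shows that some such hypothesis is necessary, even for $K=B$.

Finally, we borrow from work on parallel optimization. Our algorithm is accelerated randomized smoothing, due to Duchi, Bartlett and Wainwright~\cite{DBW12}, with the stochastic acceleration scheme of Lan~\cite{Lan12}. Its iteration count has the same exponent as the methods in~\cite{BJLLS19,CJJ20}. Our lower bounds use maxima of affine functions with decreasing offsets, as in~\cite{Nemirovski94}. In the parallel setting, smoothing saves rounds but not queries. Our contribution is to find geometries in which it saves queries, and to determine how many it can save.

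\paragraph{Our approach.}
We hide the minimizer at the end of a path of length $h$ in a tree whose nodes carry nearly orthogonal vectors. Against a deterministic algorithm, an adversary can choose each new node to be almost orthogonal to all earlier queries, so that a query uncovers only one more node. The adversary cannot anticipate a random perturbation of the query in this way.

Averaging over such perturbations gives a smooth function, which an accelerated method minimizes in far fewer than $h$ iterations. The usual variance bound would cancel this gain, since it asks for about $h$ sampled gradients. The tree avoids this cost. Among $m$ given nodes, the deepest one on a path determines which of the others lie on that path. Hence a constant number of \emph{independent} gradients estimates the mean gradient along all paths at once.

To make the domain the unit ball, we add a second convex body to the convex hull of the paths. It is large enough to absorb the perturbations, and small enough that the ordinary variance bound suffices for it.

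For the converse, we show that every geometry that is hard for deterministic algorithms contains a deep binary tree of inequalities. Averaging blocks of $N^2$ consecutive inequalities along a random path leaves fluctuations of order $1/N$. This suffices to hide $N$ such blocks from a randomized algorithm, which explains the exponent $3$.

\section{Algorithm}
\label{sec:alg}

We write $\ball$ for the Euclidean unit ball in the relevant dimension. Our method uses the following data.
\begin{enumerate}
\item[(i)] A compact convex set $Z \subseteq \ball$ with $\zero \in Z$, and a matrix $A$ of Euclidean operator norm at most $\rho>0$, such that $K = AZ$.
\item[(ii)] A random vector $\xi \in \R^n$ with $\E\|\xi\| < \infty$, and a number $\sigma>0$, such that $\xi$ has a density $\varphi$ with $\int |\varphi(u-w)-\varphi(u)|\,du \le \|w\|_2/\sigma$ for all $w \in \R^n$.
\item[(iii)] A finite set $P$ and a number $\nu \ge 0$ such that $A^\top g \in \conv(P) + \nu\ball$ whenever $\|g\|_* \le 1$.
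\end{enumerate}
The set $P$ is used only in the analysis, through the Rademacher average
\[
 \rad_m \coloneqq \max_{p_1,\dots,p_m \in P} \E \max_{z \in Z} \Big|\frac1m \sum_{i=1}^m s_i \sprod{p_i}{z}\Big|,
\]
where the $s_i$ are independent uniform signs. Algorithm~\ref{algorithm} runs for $T$ iterations with batches of size $m$, so it makes $Tm$ queries. It returns a point of $K$.

\begin{algorithm}[!h]
\caption{}
\label{algorithm}
\begin{algorithmic}[1]
\State $z_0 \gets \zero$, $x_0 \gets \zero$, $\lambda \gets (T^3\nu^2/m + 4T\rho^2/\sigma^2)^{1/2}$
\For{$t = 1,2,\dots,T$}
 \State $\alpha_t \gets 2/(t+1)$
 \State $q_t \gets (1-\alpha_t)x_{t-1} + \alpha_t A z_{t-1}$
 \State $g_t \gets \frac1m \sum_{i=1}^m \nabla f(q_t+\xi_{t,i})$, with fresh independent copies $\xi_{t,i}$ of $\xi$
 \State $z_t \gets$ the Euclidean projection of $z_{t-1} - \frac{t}{\lambda}A^\top g_t$ onto $Z$
 \State $x_t \gets (1-\alpha_t)x_{t-1} + \alpha_t A z_t$
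\EndFor
\State \Return $x_T$
\end{algorithmic}
\end{algorithm}

Let $F(x) \coloneqq \E f(x+\xi)$. This function is convex and satisfies $|F-f| \le \E\|\xi\|$. Since $f$ is Lipschitz and differentiable almost everywhere, we have $\nabla F(x) = \E \nabla f(x+\xi)$, whichever subgradients the oracle returns. Our first lemma is a smoothness estimate that involves both norms.

\begin{lemma}\label{lem:smooth}
For all $x,w \in \R^n$ we have $F(x+w) \le F(x) + \sprod{\nabla F(x)}{w} + \frac{1}{2\sigma}\|w\|_2\|w\|$.
\end{lemma}
\begin{proof}
For $\theta \in [0,1]$ we have
\[
 \nabla F(x+\theta w) - \nabla F(x) = \int \nabla f(x+u)\,\big(\varphi(u-\theta w)-\varphi(u)\big)\,du.
\]
By (ii) and $\|\nabla f\|_* \le 1$, this vector has dual norm at most $\theta\|w\|_2/\sigma$. Take its scalar product with $w$ and integrate over $\theta$. \qed
\end{proof}

Next, we split the sampling error $e_t \coloneqq A^\top(\nabla F(q_t) - g_t)$ into two parts. One is small uniformly over $Z$, and the other has small variance.

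\begin{lemma}\label{lem:noise}
We can write $e_t = e_t' + e_t''$ with
\[
 \E \max_{d \in Z-Z} \sprod{e_t'}{d} \le 4\rad_m
 \qquad\text{and}\qquad
 \E\|e_t''\|_2^2 \le \nu^2/m .
\]
\end{lemma}
\begin{proof}
Condition on the first $t-1$ iterations. Write $A^\top \nabla f(q_t+\xi_{t,i}) = p_i + w_i$, where $p_i$ is the Euclidean projection onto $\conv(P)$. Then $\|w_i\|_2 \le \nu$ by (iii), and the pairs $(p_i,w_i)$ are independent and identically distributed. Set $e_t' = \E p_1 - \frac1m\sum_i p_i$ and $e_t'' = \E w_1 - \frac1m\sum_i w_i$. The second bound follows from independence. For the first, the standard symmetrization inequality~\cite{BLM13} gives
\[
 \E \max_{d \in Z-Z} \sprod{e_t'}{d}
 \le 2\,\E\max_{z \in Z}|\sprod{e_t'}{z}|
 \le 4\,\E \max_{z \in Z}\Big|\frac1m\sum_{i=1}^m s_i\sprod{p_i}{z}\Big|.
\]
The expectation over the signs is a convex function of each $p_i$. Its maximum over $\conv(P)^m$ is therefore attained on $P^m$ and equals $\rad_m$. \qed
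\end{proof}

The two lemmas give the following rate.

\begin{theorem}\label{thm:rate}
Under assumptions (i)--(iii), Algorithm~\ref{algorithm} satisfies
\begin{equation}\label{eq:rate}
 \E f(x_T) - \min_K f \le 2\,\E\|\xi\| + 4\rad_m + \frac{3\nu}{\sqrt{Tm}} + \frac{6\rho}{\sigma T^{3/2}} .
\end{equation}
In particular, if each of the four terms is at most $\eps/12$, then $\Rand(K,\eps) \le Tm$.
\end{theorem}
\begin{proof}
Let $x^* = Az^*$ with $z^* \in Z$ minimize $f$ over $K$. Set $d_t = z_t - z_{t-1}$ and $W_t = t(t+1)/2$, so that $W_t\alpha_t = t$, $W_t(1-\alpha_t) = W_{t-1}$ and $W_t\alpha_t^2 \le 2$. We have $x_t - q_t = \alpha_t A d_t$, where $\|Ad_t\|_2 \le \rho\|d_t\|_2$, and $\|Ad_t\| \le 2$ because $K \subseteq B$. Lemma~\ref{lem:smooth} and convexity of $F$ yield
\begin{align*}
 W_tF(x_t)
 &\le W_t\big(F(q_t) + \sprod{\nabla F(q_t)}{x_t-q_t}\big) + \tfrac{2\rho}{\sigma}\|d_t\|_2\\
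 &\le W_{t-1}F(x_{t-1}) + tF(x^*) + t\sprod{A^\top g_t + e_t}{z_t-z^*} + \tfrac{2\rho}{\sigma}\|d_t\|_2 .
\end{align*}
The optimality condition for the projection gives
\[
 t\sprod{A^\top g_t}{z_t-z^*} \le \tfrac{\lambda}{2}\big(\|z_{t-1}-z^*\|_2^2 - \|z_t-z^*\|_2^2 - \|d_t\|_2^2\big).
\]
Moreover, $\sprod{e_t}{z_t-z^*} = \sprod{e_t}{z_{t-1}-z^*} + \sprod{e_t'}{d_t} + \sprod{e_t''}{d_t}$. The first summand has mean zero, and the second has mean at most $4\rad_m$ by Lemma~\ref{lem:noise}. We combine the third with the remaining terms that contain $d_t$:
\[
 \Big(t\|e_t''\|_2 + \frac{2\rho}{\sigma}\Big)\|d_t\|_2 - \frac{\lambda}{2}\|d_t\|_2^2
 \le \frac{1}{\lambda}\Big(t^2\|e_t''\|_2^2 + \frac{4\rho^2}{\sigma^2}\Big).
\]
Now sum over $t$, take expectations, and use $\|z_0-z^*\|_2 \le 1$ to obtain
\[
 W_T\big(\E F(x_T) - F(x^*)\big) \le 4W_T\rad_m + \frac{\lambda}{2} + \frac{1}{\lambda}\Big(\frac{T^3\nu^2}{m} + \frac{4T\rho^2}{\sigma^2}\Big).
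\]
The last two terms add up to $3\lambda/2$. Since $W_T \ge T^2/2$ and $|F-f| \le \E\|\xi\|$, this proves~\eqref{eq:rate}. The final claim follows from Markov's inequality. \qed
\end{proof}

To bound $\rad_m$ we will use the following maximal inequality~\cite{BLM13}. For every finite nonempty $S \subseteq [-1,1]^m$,
\begin{equation}\label{eq:massart}
 \E\max_{w \in S}\Big|\frac1m\sum_{i=1}^m s_iw_i\Big| \le \sqrt{\frac{2\ln(2|S|)}{m}} .
\end{equation}

\section{Geometries in which randomization helps}
\label{sec:sep}

We first construct the norm for our main result. Let $n$ be sufficiently large and set
\[
 h \coloneqq \lfloor \sqrt n/\ln^2 n\rfloor, \qquad
 r \coloneqq n^{3/16}, \qquad
 \eta \coloneqq 3/(\ln n)^{3/2}.
\]
Note that $h^{1/4} \le r \le h^{1/2}$. Consider the complete $n$-ary tree of depth $h$, which has at most $2n^h$ nodes. For a non-root node $v$, write $v \preceq u$ if $v$ lies on the path from the root to $u$. Given a vector $a_v \in \R^n$ for each non-root node, define $y_u \coloneqq \sum_{v \preceq u} a_v$.

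\begin{lemma}\label{lem:vectors}
The vectors $a_v$ can be chosen such that the children of each internal node carry an orthonormal basis of $\R^n$, and
\begin{equation}\label{eq:coherence}
 \big|\sprod{a_v}{y_u} - \one[v \preceq u]\big| \le \eta \qquad\text{for all } u,v.
\end{equation}
In particular, $\|y_u\|_2^2 \le 2h$ for all $u$.
\end{lemma}
\begin{proof}
Choose an independent, uniformly random orthonormal basis for each internal node. Fix $u$ and $v$, and condition on the basis that contains $a_v$. At most one summand of $y_u$ belongs to this basis, and the contribution of this basis to $\sprod{a_v}{y_u}$ is exactly $\one[v \preceq u]$.

The other summands are at most $h$ independent uniform unit vectors $a$. Each satisfies $\E e^{\theta\sprod{a_v}{a}} \le e^{\theta^2/(2n)}$ for all $\theta\in\R$. Hence \eqref{eq:coherence} fails for this pair with probability at most $2\exp(-\eta^2n/(2h)) \le 2n^{-4h}$, where we used $n \ge h^2\ln^4 n$. A union bound over at most $4n^{2h}$ pairs shows that a valid choice exists. Finally, $\|y_u\|_2^2 = \sum_{v \preceq u}\sprod{a_v}{y_u} \le (1+\eta)h$. \qed
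\end{proof}

Fix such vectors and define
\[
 C \coloneqq \{x \in r\ball : |\sprod{a_v}{x}| \le 1 \text{ for all } v\}, \qquad
 Y \coloneqq \conv\{\pm y_u\}, \qquad
 B \coloneqq C+Y.
\]
The set $B$ is a symmetric convex body, and we let $\|\cdot\|$ be the norm with unit ball $B$. By Lemma~\ref{lem:vectors},
\begin{equation}\label{eq:normfacts}
 \ball \subseteq C \subseteq B \subseteq 3\sqrt h\,\ball
 \qquad\text{and}\qquad
 \|a_v\|_* \le 2+\eta \text{ for all } v.
\end{equation}

\begin{lemma}\label{lem:det}
We have $\Det(B,1/4) \ge h$.
\end{lemma}
\begin{proof}
Consider a deterministic algorithm with queries $x_1,\dots,x_{h-1}$ and output $x_h$. We build a path $v_0,v_1,\dots,v_h$ from the root $v_0$ while it runs.

On receiving $x_t$, let $\Pi_t$ be the orthogonal projection onto the span of $x_1,\dots,x_t$. The values $\|\Pi_ta_v\|_2^2$ over the $n$ children $v$ of $v_{t-1}$ sum to at most $h$. We can thus choose a child $v_t$ with $\|\Pi_ta_{v_t}\|_2 \le \sqrt{h/n}$. By~\eqref{eq:normfacts}, we then have $\|\Pi_ta_{v_t}\|_* \le 3h/\sqrt n \le \eta$. Define
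\[
 \ell_t(x) \coloneqq -\frac13\sprod{a_{v_t} - \Pi_ta_{v_t}}{x} - \frac{t}{20h},
 \qquad
 f_t \coloneqq \max\{\ell_1,\dots,\ell_t\}.
\]
These functions are $1$-Lipschitz by~\eqref{eq:normfacts}. We answer with $f_t(x_t)$ and the gradient of the first piece that attains this value.

For $i<t$ we have $\ell_t(x_i) = -t/(20h) < -i/(20h) = \ell_i(x_i)$. Hence all answers are valid for $f \coloneqq f_h$. The output satisfies $f(x_h) \ge \ell_h(x_h) = -1/20$. On the other hand, $y_{v_h} \in B$, and \eqref{eq:coherence} gives $f(y_{v_h}) \le -(1-2\eta)/3$. For large $n$ the difference exceeds $1/4$. \qed
\end{proof}

Applying Theorem~\ref{thm:rate} to the same norm gives our main result.

\begin{theorem}\label{thm:ball}
For every sufficiently large $n$ there is a norm on $\R^n$ whose unit ball $B$ satisfies
\[
 \Det(B,1/4) \ge \Big\lfloor\frac{\sqrt n}{\ln^2 n}\Big\rfloor
 \qquad\text{and}\qquad
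 \Rand(B,\eps) = O\Big(\frac{n^{3/8}}{\eps^4}\Big)
\]
for all $\eps \in [1/\ln n,1]$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:det} it remains to prove the upper bound, for which we verify (i)--(iii).

For (i), take $Z = \frac{1}{2r}C \times \frac{1}{2\sqrt h}Y \subseteq \R^{2n}$ and $A(z',z'') = 2rz' + 2\sqrt h\,z''$. Points of $Z$ have squared length at most $1/4+1/2$, and $AZ = B$. Since $r \le \sqrt h$, we may take $\rho = 3\sqrt h \le 3n^{1/4}$.

For (ii), let $\xi$ be a centered Gaussian with covariance $\sigma^2I$. The condition on the density follows from Pinsker's inequality. Since $C \subseteq B$, we have $\|\xi\| \le \|\xi\|_2/r + \max_v|\sprod{a_v}{\xi}|$, and therefore
\[
 \E\|\xi\| \le \sigma\Big(\sqrt n/r + \sqrt{2\ln(4n^h)}\Big) \le 2\sigma n^{5/16}.
\]

For (iii), let $\|g\|_* \le 1$. Then $g$ lies in the polar of $C$, which is the convex hull of $\{\pm a_v\} \cup r^{-1}\ball$. So $\|g\|_2 \le 1$, and $g = g'+g''$ with $g' \in \conv\{\pm a_v\}$ and $\|g''\|_2 \le 1/r$. We obtain
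\[
 A^\top g = (\zero,\,2\sqrt h\,g') + (2rg,\,2\sqrt h\,g'').
\]
The second summand has length at most $2r + 2\sqrt h/r \le 4r$. Thus (iii) holds with $P = \{(\zero,\pm2\sqrt h\,a_v)\}$ and $\nu = 4r$.

To bound $\rad_m$, fix non-root nodes $v_1,\dots,v_m$. The vector $(\one[v_i \preceq u])_{i=1}^m$ is either zero or determined by the deepest $v_i$ with $v_i \preceq u$. It therefore takes at most $m+1$ values as $u$ varies. The maximum over $Y$ in the definition of $\rad_m$ is attained at one of the points $\pm y_u$. Hence \eqref{eq:massart} and \eqref{eq:coherence} give
\[
 \rad_m \le \sqrt{2\ln(2m+2)/m} + \eta .
\]

Now choose $\sigma = \eps n^{-5/16}/48$, $m = \lceil c\,\eps^{-2}\ln(2/\eps)\rceil$ and $T = \lceil c\,n^{3/8}\eps^{-4/3}\rceil$, with a large absolute constant $c$. The first term of~\eqref{eq:rate} is at most $\eps/12$. So is the second for large $n$, since $\eta \le 3\eps/\sqrt{\ln n}$. The third is at most $12/\sqrt m$ because $T \ge r^2$, and the fourth is $O(n^{9/16}/(\eps T^{3/2}))$. Both are at most $\eps/12$ for large $c$. Hence $\Rand(B,\eps) \le Tm = O(n^{3/8}/\eps^4)$. \qed
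\end{proof}

When the domain may differ from the unit ball, we do not need the body $C$ and can use much larger perturbations. This gives a larger gap, at the price of a dimension that is exponential in a power of $h$.

\begin{theorem}\label{thm:cubic}
For every integer $h \ge 1$ there are a dimension $n$ and a polytope $K \subseteq [-1,1]^n$ such that, with respect to the $\ell_\infty$-norm,
\[
 \Det(K,1/4) \ge h
 \qquad\text{and}\qquad
 \Rand(K,\eps) = O(h^{1/3}/\eps^4) \text{ for all } \eps \in (0,1].
\]
\end{theorem}
\begin{proof}
Take a tree of depth $h$ in which each internal node owns a separate block of $(64h)^h+1$ coordinates. The node has one child for each ordered pair $(j,j')$ of distinct coordinates in its block. This child $v$ carries the vector $a_v$ with entry $1$ at $j$, entry $-1$ at $j'$, and zeros elsewhere. Let $K$ be the convex hull of the vectors $y_u = \sum_{v \preceq u}a_v$ over all nodes $u$. Then $\zero \in K \subseteq [-1,1]^n \cap \sqrt{2h}\,\ball$.

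For the lower bound we proceed as in Lemma~\ref{lem:det}. Set $\gamma = 1/(8h)$ and split $[-4,4]$ into $64h$ intervals of length $\gamma$. On receiving $x_t$, the pigeonhole principle gives a child $v_t$ of $v_{t-1}$ such that $|\sprod{a_{v_t}}{x_i}| \le \gamma$ for all $i \le t$ with $\|x_i\|_\infty \le 4$. We answer according to the $1$-Lipschitz function
\[
 f_t(x) \coloneqq \max\{\|x\|_\infty - 2,\ \ell_1(x),\dots,\ell_t(x)\},
 \quad\text{where }
 \ell_t(x) \coloneqq -\tfrac14\sprod{a_{v_t}}{x} - t\gamma .
\]
Let $i<t$. If $\|x_i\|_\infty \le 4$, then $\ell_t(x_i) \le \gamma/4 - t\gamma < -\gamma/4 - i\gamma \le \ell_i(x_i)$. Otherwise, $\ell_t(x_i) < \|x_i\|_\infty/2 < \|x_i\|_\infty-2$. So all answers are valid for $f_h$. The output $x_h \in K$ satisfies $f_h(x_h) \ge -\gamma/4 - h\gamma \ge -5/32$, whereas $f_h(y_{v_h}) \le -1/2$. This proves the lower bound.

For the upper bound, take $\rho = \sqrt{2h}$, $Z = K/\rho$ and $A = \rho I$. Let $P$ consist of the signed coordinate vectors scaled by $\rho$, and let $\nu = 0$. Then (i) and (iii) hold. Let the coordinates of $\xi$ be independent with density $\frac1\tau\cos^2(\frac{\pi s}{2\tau})$ on $[-\tau,\tau]$, where $\tau = \eps/24$. This density is continuously differentiable on $\R$ and has Fisher information $\pi^2/\tau^2$. By the Cauchy--Schwarz inequality and independence,
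\[
 \int|\sprod{\nabla\varphi}{w}| \le \Big(\int_{\varphi>0} \sprod{\nabla\varphi}{w}^2/\varphi\Big)^{1/2} = \pi\|w\|_2/\tau .
\]
Hence (ii) holds with $\sigma = \tau/\pi$, and $\|\xi\|_\infty \le \tau$.

To bound $\rad_m$, restrict $y_u$ to $m$ fixed coordinates. If the restriction is nonzero, consider the deepest block in which it is nonzero. This block determines the path above it, and hence the entries of the restriction in all other blocks. Inside the block there is at most one entry $1$ and at most one entry $-1$, and their positions identify the block. So there are at most $(m+1)^2$ restrictions. By~\eqref{eq:massart}, some $m = O(\eps^{-2}\log(2/\eps))$ gives $4\rad_m \le \eps/12$. Theorem~\ref{thm:rate} now applies with $T = O(h^{1/3}\eps^{-4/3})$. \qed
\end{proof}

\section{Bounds for every geometry}
\label{sec:limit}

We return to an arbitrary norm and domain $K \subseteq B$. For $V \subseteq K$ and $\delta>0$, the \emph{sequential fat-shattering dimension} $\sfat(V,\delta)$~\cite{RST15} is the largest depth $h$ of a complete binary tree with the following property. Each internal node is labeled by a pair $(a,b) \in \R^n\times\R$ with $\|a\|_* \le 1$. For each path $s \in \{\pm1\}^h$, with labels $(a_1,b_1),\dots,(a_h,b_h)$, there is a point $y \in V$ with
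\begin{equation}\label{eq:shatter}
 s_t\big(\sprod{a_t}{y} - b_t\big) \ge \delta \qquad\text{for } t=1,\dots,h.
\end{equation}
Note that $(a_t,b_t)$ depends only on $s_1,\dots,s_{t-1}$. We set $\sfat(\emptyset,\delta) = -1$. The points for different paths are at distance at least $2\delta$, so the dimension is finite. Since $K \subseteq B$, all labels satisfy $|b| \le 1$, and $\sfat(K,\delta)=0$ for $\delta>1$.

In the \emph{SO problem with margin $\eps$}, an unknown closed convex set $Q$ contains $y+\eps B$ for some $y \in K$, and we must query a point of $K \cap Q$. For $x \notin Q$, the oracle returns a vector $a$ with $\|a\|_*=1$ and $\sprod{a}{z-x} \le 0$ for all $z \in Q$.

The upper bound below combines tools from online learning: Littlestone's predictor~\cite{Littlestone88}, experts that guess its mistakes~\cite{BPS09,ABDMNY21}, and minimax duality with symmetrization~\cite{RST15}. A related bound for binary classes appears in~\cite{HLM21}. The resulting method is not claimed to be computationally efficient.

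\begin{theorem}\label{thm:so}
The SO problem with margin $\eps$ can be solved deterministically with at most
\begin{equation}\label{eq:so}
 1 + 4\sum_{j \ge 0}(j+2)\,2^j\,\sfat(K,2^j\eps/8)
\end{equation}
queries, and the same bound holds for $\Det(K,\eps)$. Every randomized algorithm that solves the SO problem with probability $2/3$ needs at least $\sfat(K,2\eps)/3$ queries.
\end{theorem}
\begin{proof}
A \emph{cut at $x$} is an affine function $\ell(z) = \sprod{a}{z-x}+\eps$ with $\|a\|_* \le 1$. Each query $x \notin Q$ yields a cut at $x$ with $\ell(y) \le 0$. So does a first-order query at a point $x \in K$ that is not $\eps$-optimal, if $y$ denotes a minimizer.

Say that $V \subseteq K$ \emph{survives} $0$ rounds if it is nonempty. It survives $t \ge 1$ rounds if, for every $x \in K$, there is a cut $\ell$ at $x$ such that $V \cap \{\ell \le 0\}$ survives $t-1$ rounds. If $K$ does not survive $T$ rounds, an algorithm can choose $T$ queries in $K$ so that the resulting cuts exclude all of $K$, including $y$. Then one of the queries lies in $Q$ or, for minimization, the query with the smallest value is $\eps$-optimal. It thus suffices to bound $T$ under the assumption that $K$ survives $T$ rounds.

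Suppose $V$ survives $t \ge 1$ rounds, and consider the cuts $\ell$ for which $V \cap \{\ell \le 0\}$ survives $t-1$ rounds. Their open sets $\{\ell > \eps/2\}$ cover $K$, so finitely many of them do. By the minimax theorem, there is a distribution $\mu$ on these finitely many cuts with $\E_{\ell\sim\mu}\,\ell(x) \ge \eps/2$ for all $x \in K$.

Starting from $V_0 = K$, we run the following random process for $t=1,\dots,T$. Let $\mu_t$ be the above distribution for $V_{t-1}$ and the $T-t+1$ remaining rounds. Draw $\ell_t^0,\ell_t^1$ independently from $\mu_t$. A fair coin selects one of them as $\ell_t$, and we call the other one $\ell_t'$. Set $V_t = V_{t-1} \cap \{\ell_t \le 0\}$. At the end, choose $y \in V_T$ as a function of $\ell_1,\dots,\ell_T$.

Conditioned on $\ell_1,\dots,\ell_T$, the cut $\ell_t'$ still has distribution $\mu_t$. Hence $\E\sum_t\ell_t'(y) \ge T\eps/2$. Let $\Delta_j = 2^j\eps/4$, and let $M_j$ be the number of $t$ with $\ell_t'(y) \ge \Delta_j$. Every real $\theta$ satisfies $\theta \le \eps/4 + \sum_{j\ge0}\Delta_j\one[\theta \ge \Delta_j]$, so
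\begin{equation}\label{eq:layers}
 T \le \sum_{j \ge 0}2^j\,\E M_j .
\end{equation}
With $d_j = \sfat(K,\Delta_j/2)$, we claim that for every $p \in (0,1/2]$,
\begin{equation}\label{eq:ghost}
 \E M_j \le d_j\log_2(1/p) + 4pT .
\end{equation}
Taking $p = 4^{-j}/16$ and inserting into~\eqref{eq:layers} gives $T \le \sum_j(2j+4)2^jd_j + T/2$, which proves~\eqref{eq:so}.

To prove~\eqref{eq:ghost}, consider a predictor that reads $\ell_1^0,\ell_1^1,\ell_2^0,\ell_2^1,\dots$ and labels each cut by $+$ or $-$. It maintains a set $U$, initially $K$. For the next cut $\ell$, let $U^- = U \cap \{\ell \le 0\}$ and $U^+ = U \cap \{\ell \ge \Delta_j\}$. The \emph{default} label is that of the set with the larger value of $\sfat(\cdot,\Delta_j/2)$, with ties broken in favor of $-$. If $U \neq \emptyset$, the other set has strictly smaller dimension than $U$, since otherwise we could join two trees under a new root. With probability $1-p$, the predictor announces the default and keeps $U$. With probability $p$, it \emph{deviates}: it announces the other label and replaces $U$ by the corresponding set. These random choices are independent of each other and of the process.

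Let $X_t = 1$ if $\ell_t^0$ and $\ell_t^1$ receive the same label. Otherwise, let $X_t = 2$ if $\ell_t$ is labeled $-$, and $X_t = 0$ if not. The fair coin of step $t$ is independent of both labels and of the past, so $\E\prod_tX_t = 1$.

Now fix an outcome of the process, and hence $y$. Consider the run of the predictor that deviates exactly when $y$ contradicts the default, meaning that the default is $+$ and $\ell(y) \le 0$, or that it is $-$ and $\ell(y) \ge \Delta_j$. In this run $y$ never leaves $U$, so there are at most $d_j$ deviations. The run therefore has probability at least $p^{d_j}(1-p)^{2T}$. It labels every $\ell_t$ by $-$, and every $\ell_t'$ counted in $M_j$ by $+$, so that $\prod_tX_t \ge 2^{M_j}$. We conclude that
\[
 1 \ge p^{d_j}(1-p)^{2T}\,\E\,2^{M_j}.
\]
Jensen's inequality and $\log_2\frac{1}{1-p} \le 2p$ now give~\eqref{eq:ghost}.

For the lower bound, take a tree of depth $h = \sfat(K,2\eps)$ and a uniformly random path $s$. Let $Q$ be defined by the inequalities $s_t(\sprod{a_t}{z}-b_t) \ge \eps$ for $t=1,\dots,h$. By~\eqref{eq:shatter}, it contains $y+\eps B$ for some $y \in K$. Let the oracle return the first violated inequality, and also reveal all signs up to its index. For any query, each unrevealed inequality is violated with probability at least $1/2$, conditioned on the preceding signs. So the largest index returned grows by at most $2$ per query in expectation, where a success counts as index $h+1$. By Markov's inequality, $T$ queries succeed with probability at most $2T/(h+1)$. \qed
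\end{proof}

If $\sfat(K,\delta) = O(\delta^{-p})$ for some $p>1$ and $\sfat(K,2\eps) = \Omega(\eps^{-p})$, then both bounds are $\Theta(\eps^{-p})$, so randomization gains at most a constant factor in the SO model.

Theorem~\ref{thm:so} also separates the two oracles for the norm of Theorem~\ref{thm:ball}. Keep two children $v,v'$ of each internal node, and label the node by $((a_v-a_{v'})/5,\,0)$. By~\eqref{eq:coherence} and~\eqref{eq:normfacts}, this shows $\sfat(B,1/6) \ge \lfloor\sqrt n/\ln^2n\rfloor$. Hence even randomized algorithms need $\Omega(\sqrt n/\log^2n)$ queries for the SO problem with margin $1/12$.

It remains to show that a deep tree is also an obstacle for randomized first-order algorithms.

\begin{lemma}\label{lem:rand}
For every $\delta \in (0,1]$ we have $\sfat(K,\delta) \le 10^6\,(\Rand(K,\delta/8)+1)^3/\delta^2$.
\end{lemma}
\begin{proof}
Let $h = \sfat(K,\delta)$ and $N = \lfloor(\delta^2h/10^4)^{1/3}\rfloor$. The claim is immediate for $N=0$. For $N \ge 1$ it suffices to show $\Rand(K,\delta/8) > N/4$. Set $k = \lfloor h/N\rfloor$ and $\gamma = \delta/(8N)$. Then $\gamma^2k \ge \delta^2h/(128N^3) \ge 72$.

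Choose a uniformly random path $s$ in the tree, and split its first $Nk$ steps into consecutive blocks $I_1,\dots,I_N$ of length $k$. Define $\ell_0(x) \coloneqq \|x\|-2$ and
\[
 \ell_i(x) \coloneqq \frac{1}{2k}\sum_{t \in I_i}s_t\big(b_t-\sprod{a_t}{x}\big) - i\gamma \qquad\text{for } i=1,\dots,N.
\]
The function $f \coloneqq \max\{\ell_0,\dots,\ell_N\}$ is convex and $1$-Lipschitz, and $\min_Kf \le -\delta/2$ by~\eqref{eq:shatter}. The oracle answers with the first piece that attains the maximum, using a fixed choice of subgradients for $\ell_0$. If $\|x\| \ge 5$, this piece is $\ell_0$. By averaging over the random bits of the algorithm, it is enough to show that a deterministic algorithm with $T \le N/4$ queries succeeds with probability less than $2/3$.

Let $J_q$ be the largest index of a piece used in the first $q$ answers, with $J_0=0$. Fix a sequence $0=j_0 \le j_1 \le \dots \le j_T \le N$. Simulate the algorithm, answering its $q$-th query $x_q$ according to $\max\{\ell_0,\dots,\ell_{j_q}\}$. In this simulation, $x_q$ depends only on the signs in the first $j_{q-1}$ blocks. On the event that $J_q=j_q$ for all $q$, the simulation agrees with the true run.

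Suppose that $m_q \coloneqq j_q-j_{q-1} \ge 2$. Then this event requires
\begin{equation}\label{eq:jump}
 \|x_q\| \le 5 \qquad\text{and}\qquad \ell_{j_q}(x_q) \ge \ell_{j_{q-1}+1}(x_q).
\end{equation}
Condition on the first $j_{q-1}$ blocks. Then~\eqref{eq:jump} requires a sum of $2k$ martingale differences, each bounded by $3/k$, to be at least $(m_q-1)\gamma$. By Azuma's inequality, this has probability at most
\[
 \exp\big(-(m_q-1)^2\gamma^2k/36\big) \le e^{-2(m_q-1)}.
\]
The event~\eqref{eq:jump} is determined by the first $j_q$ blocks, so these bounds multiply over $q$. Summing over all sequences, we get
\[
 \E\,e^{J_T} \le \Big(1 + e + \sum_{m \ge 2}e^{m}e^{-2(m-1)}\Big)^T \le e^{2T}.
\]
Hence $J_T=N$ holds with probability at most $e^{2T-N} \le e^{-1/2}$.

Now fix a sequence with $j_T<N$. The simulated output $x$ does not depend on the last block. Success requires $x \in K$ and $\ell_N(x) \le -3\delta/8$. In that case a sum of $k$ martingale differences, each bounded by $1/k$, is at most $-2N\gamma$. By Azuma's inequality, this has probability at most $\exp(-2N^2\gamma^2k) \le e^{-144N^2}$. There are at most $(N+1)^N \le e^{N^2}$ sequences. The total success probability is thus at most $e^{-1/2}+e^{-143} < 2/3$. \qed
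\end{proof}

Together with Theorem~\ref{thm:so}, this bounds the gain from randomization in every geometry.

\begin{theorem}\label{thm:limit}
There is an absolute constant $c$ such that, for every $n$, every norm on $\R^n$, every nonempty compact convex subset $K$ of its unit ball, and every $\eps \in (0,1]$,
\[
 \Det(K,\eps) \le c\,\frac{\log(2/\eps)}{\eps^3}\,\big(\Rand(K,\eps/64)+1\big)^3 .
\]
The exponent $3$ of the last factor cannot be lowered.
\end{theorem}
\begin{proof}
Only the terms with $2^j \le 8/\eps$ contribute to~\eqref{eq:so}, and $\sfat(K,\cdot)$ is non-increasing. Thus $\Det(K,\eps) \le 1 + O(\eps^{-1}\log(2/\eps))\cdot\sfat(K,\eps/8)$. Apply Lemma~\ref{lem:rand} with $\delta = \eps/8$. For the last claim, take $\eps=1/4$ and let $h \to \infty$ in Theorem~\ref{thm:cubic}. \qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDMNY21}
Alon, N., Ben-Eliezer, O., Dagan, Y., Moran, S., Naor, M., Yogev, E.: Adversarial laws of large numbers and optimal regret in online classification. In: STOC (2021)

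\bibitem{BPS09}
Ben-David, S., P\'al, D., Shalev-Shwartz, S.: Agnostic online learning. In: COLT (2009)

\bibitem{Blanchard24}
Blanchard, M.: Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. arXiv:2404.06720 (2024)

\bibitem{BLM13}
Boucheron, S., Lugosi, G., Massart, P.: Concentration Inequalities: A Nonasymptotic Theory of Independence. Oxford University Press (2013)

\bibitem{BGP17}
Braun, G., Guzm\'an, C., Pokutta, S.: Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. IEEE Trans. Inf. Theory \textbf{63}(7) (2017)

\bibitem{BJLLS19}
Bubeck, S., Jiang, Q., Lee, Y.T., Li, Y., Sidford, A.: Complexity of highly parallel non-smooth convex optimization. In: NeurIPS (2019)

\bibitem{CJJ20}
Carmon, Y., Jambulapati, A., Jiang, Q., Jin, Y., Lee, Y.T., Sidford, A., Tian, K.: Acceleration with a ball optimization oracle. In: NeurIPS (2020)

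\bibitem{DHHW}
Dadush, D., Hojny, C., Huiberts, S., Weltge, S.: A simple method for convex optimization in the oracle model. In: IPCO (2022). arXiv:2011.08557

\bibitem{DBW12}
Duchi, J.C., Bartlett, P.L., Wainwright, M.J.: Randomized smoothing for stochastic optimization. SIAM J. Optim. \textbf{22}(2) (2012)

\bibitem{HLM21}
Hanneke, S., Livni, R., Moran, S.: Online learning with simple predictors and a combinatorial characterization of minimax in 0/1 games. In: COLT (2021)

\bibitem{JLSW20}
Jiang, H., Lee, Y.T., Song, Z., Wong, S.C.: An improved cutting plane method for convex optimization, convex-concave games and its applications. In: STOC (2020)

\bibitem{JKLSZ23}
Jordan, M.I., Kornowski, G., Lin, T., Shamir, O., Zampetakis, M.: Deterministic nonsmooth nonconvex optimization. In: COLT (2023)

\bibitem{Lan12}
Lan, G.: An optimal method for stochastic composite optimization. Math. Program. \textbf{133} (2012)

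\bibitem{Littlestone88}
Littlestone, N.: Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. Mach. Learn. \textbf{2} (1988)

\bibitem{MNS26}
Menart, M., Nikolov, A., Shamir, O.: Stronger memory-query tradeoffs for convex optimization: the limitations of subquadratic memory. arXiv:2607.24827 (2026)

\bibitem{Nemirovski94}
Nemirovski, A.: On parallel complexity of nonsmooth convex optimization. J. Complexity \textbf{10}(4) (1994)

\bibitem{NY83}
Nemirovski, A., Yudin, D.: Problem Complexity and Method Efficiency in Optimization. Wiley (1983)

\bibitem{RST15}
Rakhlin, A., Sridharan, K., Tewari, A.: Sequential complexities and uniform martingale laws of large numbers. Probab. Theory Relat. Fields \textbf{161} (2015)

\bibitem{SST11}
Srebro, N., Sridharan, K., Tewari, A.: On the universality of online mirror descent. In: NIPS (2011)

\bibitem{Sridharan12}
Sridharan, K.: Learning from an Optimization Viewpoint. Ph.D. thesis, Toyota Technological Institute at Chicago (2012)

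\bibitem{WS16}
Woodworth, B., Srebro, N.: Tight complexity bounds for optimizing composite objectives. In: NIPS (2016)

\bibitem{WS19}
Woodworth, B., Srebro, N.: Open problem: the oracle complexity of convex optimization with limited memory. In: COLT (2019)

\end{thebibliography}

\end{document}
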